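\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathbb T}
\newcommand{\hs}[1]{\|#1\|_{\rm HS}}
\newcommand{\ve}{\varepsilon}
\begin{document}

\centerline{\Large\bf On the Anderson Transition in Wegner's $k$-Orbital Model.}
\vskip 0.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the gauge-invariant Wegner $k$-orbital model on $\mathbb Z^d$, $d\ge3$, passes from localized to extended states where its nonlinear $\sigma$-model predicts, up to constant factors. With variances $1/k$ inside a site and $V/k^2$ between neighbouring sites, the spectrum is purely absolutely continuous where $V(4-E^2)$ is large, and pure point where it is small. Both thresholds depend only on $d$, for all $k\ge CV^2$. Thus the critical coupling stays of order one as $k\to\infty$. For large $V$ the transition takes place inside the semicircle, at a distance of order $1/V$ from its edges.
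\end{abstract}

\section{Introduction}

The $k$-orbital model was introduced by Wegner \cite{W}, and Sch\"afer and Wegner \cite{SW} derived from it the nonlinear $\sigma$-model of Anderson localization. A short derivation which bypasses the Hubbard--Stratonovich transformation was outlined by Fyodorov \cite[Appendix A]{F}, whose normalization we use. The Hamiltonian $H$ acts on $\ell^2(\mathbb Z^d)\otimes\mathbb C^k$. Its entries are centred Gaussian variables, complex off the diagonal and independent up to Hermiticity. Their variance is $J/k$ inside a site, $V/k^2$ between nearest neighbours, and zero otherwise. Almost surely $H$ is essentially self-adjoint and its spectrum is the whole line.

The $\sigma$-model emerges as $k\to\infty$ with $J$ and $V$ fixed. At energy $E$ its coupling constant is proportional to $V(4J-E^2)/J^2$. The central prediction of the theory is that for $d>2$ this number decides whether the states of $H$ are localized or extended. In particular, the transition should occur at $V/J$ of order one, when the hopping blocks have norm only of order $k^{-1/2}$. Peled, Schenker, Shamis and Sodin \cite{PSSS} recorded this as a conjecture and proved one half of it: localization when $V/J$ is below a constant.

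To our knowledge the other half has remained open. Ordered phases are known for simplified hyperbolic $\sigma$-models \cite{SZ,DSZ}, but these results do not transfer to $H$. Delocalization for band matrices in $d\ge3$ is proved in \cite{DYYY} on tori of polynomial size, with the band width as the large parameter. In infinite volume, the recent preprint \cite{OAI} obtains an interval of absolutely continuous spectrum for the Anderson model at sufficiently weak disorder, without locating the transition. Mobility edges have been located on trees of large degree \cite{AL}.

Our goal is to establish the predicted phase diagram, on both sides, up to constants. By scaling we take $J=1$.

\begin{theorem}
For every $d\ge3$ there are constants $0<c_d<C_d<\infty$ with the following property. Let $V>0$ and $k\ge C_dV^2$. Then almost surely the spectrum of $H$ is

{\rm(a)} purely absolutely continuous on $\{E:\ V(4-E^2)>C_d\}$;

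{\rm(b)} pure point on $\{E:\ V(4-E^2)<c_d\}$.
\end{theorem}

Part (a) gives the missing half of the conjecture, in order of magnitude. Part (b) extends the result of \cite{PSSS} to large $V$, where the two phases coexist inside the semicircle. We do not prove that the transition is sharp, and we treat only the unitary class.

For (a) we reveal the disorder gradually and replace the unrevealed part by a self-consistent absorbing potential. This is the method of random characteristics \cite{vSW}. Three quantities are carried along: a fourth moment of the resolvent, the linearization of the self-consistent equation, and the inverse of the Laplacian supplied by the Ward identity. The same three are used in \cite{OAI}, building on \cite{EKYY,BDH}. That preprint also restores self-consistency at intervals and switches off the absorber near rare bad regions.

The new difficulty is uniformity in $k$ and $E$. In units of the level spacing the hopping is unbounded as $k\to\infty$, and a local defect has unbounded rank, so not even a factor $\log k$ may be lost. We handle this in Section 2.2 by replacing $H$ with a bounded, almost local operator. Bad regions are removed by resampling, as in \cite{MT}, and are put back after a long stretch of the flow. A codimension estimate shows that they then create no dangerous resonance. Technical proofs are in Appendices A--C.

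\section{Extended and localized states in the $k$-orbital model.}

\subsection{Units and conventions.}

Fix $E$, and let $m$ be the Stieltjes transform of the semicircle law at $E+i0$. Let $\beta_0$ be a small constant. Put $\varrho=\im m$ in case (a), $\varrho=\min(1,\sqrt{\beta_0/V})$ in case (b), and $\beta=V\varrho^2$. For suitable $c_d,C_d$ the hypotheses say that $\beta$ is large in case (a), that $\beta\le\beta_0$ in case (b), and that in both cases
\[
\im m\le\varrho\le1,\qquad k\varrho^4\ge\max(1,\beta^2).
\]
From now on $H$ stands for $k\varrho(H-E)$, so the hopping entries have variance $\beta$. We fix $\eta\in(0,1]$ and work on discrete tori $\T$ with the sup-distance. We write $P_x$ for the projection on the site $x$, $X_{xy}$ for blocks, and $X(f)=\langle f,Xf\rangle$ for quadratic forms. For a resolvent $G$ set
\[
g_x=\Tr G_{xx}-\kappa,\qquad \kappa=\re m/\varrho .
\]

Each estimate involves a large parameter $\lambda$, with $|\T|\le\lambda^D$ for a fixed $D$. Constants never depend on $k,V,E,\eta,\lambda$. An assertion holds \emph{with high probability} (w.h.p.) if, for each fixed $p$, it fails with probability at most $\lambda^{-p}$ once $\lambda$, and in case (a) also $\beta$, is large. Constants in the assertion may depend on $p$. We write $X\prec Y$ if $X\le\lambda^\ve Y$ w.h.p.\ for each fixed $\ve>0$. A matrix or number is \emph{negligible} if its Hilbert--Schmidt norm is $O(\lambda^{-Q})$ with $Q$ as large as we wish; the two lengths $r\ll h$ below may depend on $Q$. Only finitely many values of $D,p,\ve,Q$ are used, and they depend only on $d$.

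To \emph{add noise} at a site $x$ for a time $t$ is to add $B_{xx}(t)+\kappa t$ to $H_{xx}$, where $B_{xx}$ is a Hermitian Brownian motion with entries of variance $t$. To add noise on an edge $xy$ is to add a complex matrix Brownian motion to $H_{xy}$, its adjoint to $H_{yx}$, and $\kappa t$ to both $H_{xx}$ and $H_{yy}$. Let a complex potential $\zeta_x$ move by $-g_x\,dt$ while $x$ receives noise, and by $-g_y\,dt$ for each edge $xy$ receiving noise. It\^o's formula then gives
\begin{equation}\label{ito}
dG=-G\,dB\,G,\qquad G=(H-i\eta-\zeta)^{-1}.
\end{equation}
The quadratic variation of $X\,dB_{uv}Y$ in Hilbert--Schmidt norm is $\hs X^2\hs Y^2dt$, and that of its trace is $\hs{YX}^2dt$. We estimate such martingales by the Burkholder--Davis--Gundy inequality in Hilbert space, whose constants do not depend on $k$.

Put $s^*=\beta^{1.01}$ in case (a) and $s^*=1/2$ in case (b). Let $H^0$ be block diagonal, each block being a GUE matrix with entries of variance $k\varrho^2-s^*$, minus $k\varrho E+\kappa(s^*+2d\beta)$. Adding noise for a time $\beta$ on all edges and $s^*$ at all sites produces our model. We show in Appendix C that, for $\im w\ge1$, w.h.p.
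\begin{equation}\label{gue}
\Big|\Tr(H^0_{xx}-w)^{-1}-\frac m\varrho\Big|\lesssim\Big(\frac{|w|+s^*+\beta}{k\varrho^4}\Big)^{1/2}+\frac{\lambda^\ve}{\sqrt{\im w}} .
\end{equation}

A random pair $(H,\A)$ with $\A\subset\T$ is \emph{admissible} if $H$ is obtained from $H^0$ as follows. Noise is added in rounds of deterministic lengths, with total length $O(\lambda^{1/8})$, on sets determined by the past. Each edge receives time $\beta$, each site at most $s^*$, and each site outside $\A$ exactly $s^*$. Adding the missing noise gives a matrix with the law of the model, which we call the \emph{completion}. Sites in $\A$ are \emph{active}. An \emph{absorber} is a function $\zeta$ supported on $\A$ and satisfying $\lambda^{-D}\le|\zeta_x|\le2\im\zeta_x\le4$ there.

\subsection{A bounded substitute for the Hamiltonian.}

A hopping block now has norm of order $\sqrt{\beta k}$, so the usual locality estimates are of no use. We work instead with
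\[
R=(H-i\eta-iL)^{-1},\qquad L=\lambda^{1/2}.
\]
The following lemma is proved in Appendix A.

\begin{lemma}\label{local}
There are constants $r$ and $A$ such that, for an admissible pair, w.h.p.:

{\rm(i)} $\hs{RP_x}^2+\hs{P_xR}^2\lesssim L^{-1/2}$, and $R_{xy}$ is negligible for $|x-y|>r$.

{\rm(ii)} A round of length $t$ changes $R$ by $\prec\sqrt{t/L}$ in operator norm, up to a negligible error.

{\rm(iii)} Suppose a second admissible pair, possibly on another torus, is built from the same $H^0$, noise and rounds on a deterministic set. Then $R_{xy}-R'_{xy}$ and $\Tr(R_{xx}-R'_{xx})$ are negligible at depth greater than $r$ in that set.

{\rm(iv)} $\|(H-i\eta-\zeta)^{-1}\|\le\lambda^A$ for all absorbers $\zeta$. Here $A$ does not depend on $Q$.
\end{lemma}

Let $w$ be block diagonal, with $\|w\|\le4$ and $\im w\ge0$, and let $G=(H-i\eta-w)^{-1}$. Put $\omega=w-iL$. Then $G=R+G\omega R$, and
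\begin{equation}\label{Z}
Z:=\omega^{-1}-R\quad\text{satisfies}\quad Z^{-1}=\omega+\omega G\omega .
\end{equation}
The operator $Z$ is bounded and has range $r$ up to a negligible error. If $w$ is an absorber, then $\im Z\ge\im w/(2\lambda)$, because $\im R\le1/L$. By (i) and (iv), $\hs G$ is bounded by a power of $\lambda$. Hence the errors in the comparisons below also have negligible block traces: apart from $\Tr(R_{xx}-R'_{xx})$, each error term contains two Hilbert--Schmidt factors, one of them negligible.

Only a few orbitals per site matter. By (i) we can choose a projection $\Pi_x\le P_x$ of rank at most $\lambda^2$ whose range contains the left singular vectors of $P_xR$ and the right singular vectors of $RP_x$ with singular values above $L^{-3/2}$. For a set $\Sigma$ put $\Pi=\sum_{x\in\Sigma}\Pi_x$ and $\Pi^\perp=P_\Sigma-\Pi$. Then $\|\Pi^\perp R\|+\|R\Pi^\perp\|\prec L^{-3/2}$. By (ii) this remains true, with the same $\Pi$, after further noise for a time $O(1/\lambda)$. So $Y=\Pi^\perp\omega R$ has norm $\prec L^{-1/2}$. Since $1-Y=1-\Pi^\perp+\Pi^\perp\omega Z$,
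\begin{equation}\label{low}
Z^{-1}=(1-Y)^{-1}\big[(1-\Pi^\perp)Z^{-1}+\Pi^\perp\omega\big].
\end{equation}
There is a mirror identity on the right.

Call two sites $*$-adjacent if they are at sup-distance one. The \emph{clusters} of $\A$ are the $*$-components of the $h$-neighbourhood of $\T\setminus\A$. We call $\A$ \emph{$\lambda$-tame} if its clusters have diameter at most $\lambda$ and every nearest-neighbour component of $\A$ has diameter greater than $\lambda$. Given any set, let $O$ be its union with the clusters that it meets. The sites within distance $h$ of both $O$ and its complement are then all active. We call them the \emph{surface} of $O$.

\begin{lemma}\label{decay}
Assume the conclusions of Lemma \ref{local}. Let $\A$ be $\lambda$-tame and let $w=s\theta$ be an absorber with $|\theta-i|\le1/4$ and $s\le1$. Then $G_{xy}$ is negligible for active $x,y$ with $|x-y|\ge\lambda^3/s$. If two such systems are as in {\rm(iii)} on a ball, with the same absorber there, then their $G_{xy}$ and $g_x$ agree up to negligible errors at active sites of depth at least $2\lambda^3/s$.
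\end{lemma}

\begin{proof}
This is a Combes--Thomas argument. Let $O_l$ come from the ball of radius $4\lambda l$ about $x$, with surface $\Sigma_l$, and let $\chi$ be the indicator of its complement. Put $\psi=Z^{-1}P_x$ and $F_l=\sum_{y\in\A\setminus O_l}\hs{\psi_y}^2$. Up to negligible errors,
\[
\frac s\lambda F_l\lesssim\im\Tr(\chi\psi)^*Z\chi\psi=\im\Tr(\chi\psi)^*[Z,\chi]\psi\lesssim\hs{P_{\Sigma_l}\psi}^2\le F_{l-1}-F_{l+1}.
\]
Thus $F_{l+1}\le(1-cs/\lambda)F_{l-1}$ up to a negligible error, and $F_l$ is negligible for $l$ of order $\lambda^2/s$. For such $l$ the matrix $Z'(1-\chi)\psi-P_x$ is negligible. Applying $Z'^{-1}$ gives the second claim.
\end{proof}

\subsection{Tuned states and their flow.}

Until Section 2.7 we are in case (a), with $\lambda\ge\beta$. Put $\delta=1/\log\beta$. A \emph{state} consists of $H$, $\A$, a number $s>0$ and a function $\theta$ on $\A$, such that for $G=(H-i\eta-s\theta)^{-1}$ both $\theta_x$ and $g_x$ equal $i+O(\delta)$ on $\A$. It is \emph{tuned} if $\theta=g$. Site indices now run over $\A$. Put $\gamma=s\im\theta$ and
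\begin{gather*}
T_{xy}=\hs{G_{xy}}^2,\qquad q=s\max_x\sum_y(T_{xy}^2+T_{yx}^2),\qquad K_{xy}=s\Tr G_{xy}G_{yx},\\
\E(f)=\sum_x\gamma_x\im g_x\,f_x^2-\sum_{x,y}\gamma_x\gamma_yT_{xy}f_xf_y,\qquad\Gamma_\mu=(\E+\mu)^{-1}.
\end{gather*}
Here $f$ is real and $\E$ is regarded as a symmetric matrix.

Let $\iota=(\sqrt\gamma,\sqrt\eta)$ map $(\ell^2(\A)\oplus\ell^2(\T))\otimes\mathbb C^k$ to $\ell^2(\T)\otimes\mathbb C^k$, and put $W=\iota^*G\iota$. The Ward identity reads $\im W=W^*W=WW^*$. Therefore
\begin{equation}\label{ward}
\|W\|\le1,\qquad\|G_{\A\A}\|\lesssim\frac1s,\qquad\sum_y(T_{xy}+T_{yx})\lesssim\frac1s,\qquad\E(f)=\frac12\hs{[f,W]}^2,
\end{equation}
where $f$ vanishes on the second summand. So $\E$ is a Dirichlet form with conductances $\gamma_x\gamma_yT_{xy}$ and a nonnegative killing term.

\begin{lemma}\label{tune}
Change $\theta$ by $u$, with $\|u\|_\infty=\ve=O(\delta)$. Then $g$ changes by $Ku+O(\ve^2)$, and $G_{xy}$ changes by $O(\ve\min(1,s^{-1/2}))$ in Hilbert--Schmidt norm. Moreover $\|K\|$ and $q^{1/4}$ change by $O(\ve)$, and $\E(f)$ by a factor $1+O(\ve)$. If $\|K\|\le\lambda^{-c}$ for a fixed $c>0$, the state can be tuned by such a change with $\ve\lesssim\|\theta-g\|_\infty$.
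\end{lemma}

\begin{proof}
On the active sites $G'-G=sGuG'$. With \eqref{ward} this gives the claims on $g$ and $G_{xy}$. It also shows that a row or column of $G'-G$ has squared norm $O(\ve^2/s)$, which gives the claim on $q$. For $K$ use $\langle f,Kf'\rangle=s\Tr fGf'G$ and $\hs{fG_{\A\A}}^2\lesssim\|f\|_2^2/s$. For $\E$ put $v=su/\gamma$ and note that
\[
[f,\iota^*G'\iota]=(1-Wv)^{-1}[f,W](1-vW)^{-1}.
\]
Finally, $\|K\|_{\infty\to\infty}\lesssim1$, and $\|K^l\|_{\infty\to\infty}\le\lambda^{D/2-lc}\le1/4$ for a fixed $l$. So $1-K$ has a bounded inverse on $\ell^\infty$. Brouwer's theorem now solves $u=(1-K)^{-1}(g-\theta+O(\|u\|_\infty^2))$.
\end{proof}

We add noise on $\A$, let $s$ decrease at unit speed, and let $\zeta=s\theta$ move as in \eqref{ito}. Whenever $s$ has halved, and at the end, we tune the state by Lemma \ref{tune}. We call this process the \emph{flow}. It is analysed in Appendix B, with the following result.

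\begin{prop}\label{flow}
Let $\lambda^{-D}\le s_{\rm f}\le s_{\rm i}\le\lambda^D$ and $0<\mu\le\delta s_{\rm f}$. Let $b(s)=\min(b_0,b_1\sqrt s)$ lie in $[\lambda^{-D},\lambda^{-c}]$ for $s\in[s_{\rm f},s_{\rm i}]$. Suppose a tuned state at $s=s_{\rm i}$ has $q\lesssim b(s_{\rm i})$ and $\|K\|\le\lambda^{-c}$, and that its matrix $\Gamma_\mu=\Gamma^{\rm i}$ satisfies
\begin{equation}\label{hyp}
\Gamma^{\rm i}(\nu)\lesssim(1/s_{\rm i}+\delta/s)\|\nu\|_2^2+b(s)\|\nu\|_1^2\qquad\text{for all }\nu\text{ and all }s\in[s_{\rm f},s_{\rm i}].
\end{equation}
Then w.h.p.\ the flow reaches $s_{\rm f}$. From any value $s$ onwards, the jumps of $\theta$ and the changes of $g_x$ and of $G_{xy}$ (in Hilbert--Schmidt norm) are $\prec b(s)^{1/2}$. At the end
\[
q\prec b(s_{\rm f}),\qquad\|K\|\prec(s_{\rm f}/s_{\rm i})^{1/2}+b(s_{\rm f})^{1/4},\qquad\Gamma_\mu\le(1+O(\delta))(\Gamma^{\rm i}+1/s_{\rm f}).
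\]
\end{prop}

The condition $d\ge3$ enters when we verify \eqref{hyp}. Put $2^*=2d/(d-2)$. On a torus of side $n$ one has the Sobolev inequality $\|f\|_{2^*}^2\lesssim\|\nabla f\|_2^2+n^{-2}\|f\|_2^2$. By duality and H\"older's inequality, a bound $\|f\|_{2^*}^2\le S(\E+\mu)(f)$ implies
\begin{equation}\label{sob}
\Gamma_\mu(\nu)\le S\min\big(\|\nu\|_1^2,\ \alpha\|\nu\|_2^2+\alpha^{-1/2}\|\nu\|_1^2\big)\qquad\text{for all }\alpha\ge1 .
\end{equation}

\subsection{The multiscale construction.}

Let $M$ be a large integer depending on $d$, and put
\[
a=\frac1{100d},\quad p_0=60d^2M,\quad\lambda_j=\beta^{M^{j+1}},\quad s_j=1/\lambda_j,\quad\mu_j=s_j^{14d},\quad n_j=\lceil\lambda_j^{10d}\rceil .
\]
Let $\T_j$ be the torus of side $n_j$. The constants are chosen in the following order: $M$; then $D$ and $p$; then $A$ and $N=8p$; then $Q,r,h$; and last the lower bound on $\beta$.

A pair $(H,\A)$ on $\T_j$ is \emph{regular} if $\A$ is $\lambda_j$-tame and there is a tuned state with $s=s_j$ such that:
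\begin{itemize}
\item[(R1)] $|g_x-i|\le(2-2^{-j})\delta$; each $\im G_{xx}$ has $N$ eigenvalues at least $2^{-j}\beta^{-2}$; and $\hs{G_{xy}}\ge2^{-j}\beta^{-2}$ for nearest neighbours;
\item[(R2)] $q\le s_j^a$ and $\|K\|\le s_j^a$;
\item[(R3)] $\Gamma_{\mu_j}(\nu)\le3s_j^{-1}\|\nu\|_2^2+s_j^a\|\nu\|_1^2$ for all $\nu$.
\end{itemize}

Attach to each site an independent \emph{seed}. It consists of $H^0_{xx}$ and all the Brownian motions to be used at $x$ and on its $d$ forward edges. On any torus of side at least $n_j$ we define admissible pairs $(H_j,\A_j)$ in which each active site lacks noise for exactly the time $s_j$. At level $0$ all sites are active.

Call $x$ \emph{bad} at level $j$ if the seeds in the cube of side $n_j$ centred at $x$, with periodic boundary conditions, produce an irregular pair at level $j$. To obtain $\A_{j+1}$, remove from $\A_j$ all sites within distance $\ell=\lambda_{j+1}^{1/(20d)}$ of a bad point, and then all components of diameter at most $\lambda_{j+1}$. To obtain $H_{j+1}$, add fresh noise on $\A_j\setminus\A_{j+1}$ for the time $s_{j+1}$, and then on $\A_j$ for the time $s_j-s_{j+1}$. By induction, the pair of level $j$ at $x$ depends only on the seeds within distance $3\lambda_j$.

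\begin{prop}\label{main}
For large $\beta$ and all $j\ge0$, the pair $(H_j,\A_j)$ on $\T_j$ is regular with probability at least $1-\lambda_j^{-p_0}$.
\end{prop}

We first prove this for $j=0$, taking $\lambda=\beta$. Start from $H^0$ and $\zeta=i(s^*+2d\beta)$. By \eqref{gue} and Cauchy's formula, $g_x-i$ and $s^*\Tr G_{xx}^2$ are $O(\beta^{-0.49})$. Add the edge noise as in \eqref{ito}. By \eqref{ward}, each row and column of $G$ changes by $\prec\sqrt\beta/s^*$ in Hilbert--Schmidt norm, and $g_x$ changes by $\prec1/s^*$. We arrive at a state with $s=s^*$ and
\[
\theta,g=i+O(\beta^{-0.49}),\qquad T_{xx}=\frac{1+o(1)}{s^*},\qquad q\lesssim\frac1{s^*},\qquad\|K\|\prec\beta^{-0.005}.
\]

Consider the two quantities
\begin{equation}\label{two}
T_{xy}\quad\text{for nearest neighbours},\qquad\hs{\im G_{xx}}^2=\tfrac12(T_{xx}-\re\Tr G_{xx}^2).
\end{equation}
They are squared norms of martingales, so their drifts are nonnegative. Their martingale parts have quadratic variation $\lesssim\|G\|^4s^{-1}dt\lesssim s^{-5}dt$. While the edge noise is added, the drift of $T_{xy}$ is at least $T_{xx}T_{yy}$. Hence both quantities are $\gtrsim\beta^{-1.02}$ at $s=s^*$, and they remain so after tuning.

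It follows that $\E(f)\gtrsim\beta\|\nabla f\|_2^2$, so \eqref{sob} holds with $\mu=\mu_0$ and $S\lesssim1/\beta$. We may therefore run the flow from $s^*$ to $s_0$ with
\[
b(s)=\beta^{-1}\min\big(1,\sqrt{s/(\delta\beta)}\big).
\]
This gives (R2), (R3) and the first part of (R1).

Down to $s=\beta^{3/4}$ the martingale parts of \eqref{two} are $\prec\beta^{-3/2}$, and each tuning moves a block of $G$ by at most $\beta^{-0.8}$. At that moment $\|G\|\lesssim\beta^{-3/4}$. Afterwards the blocks move by $\prec\beta^{-9/16}$. At the end, therefore, the quantities \eqref{two} are still $\gtrsim\beta^{-1.02}$, while $\|\im G_{xx}\|^2\prec\beta^{-9/8}$ and $\Tr\im G_{xx}\le2$. The rest of (R1) follows.

\subsection{The induction step.}

We work on $\T_{j+1}$ with $\lambda=\lambda_j$ and $s'=s_{j+1}=\lambda^{-M}$. Below, $\lambda^{O(1)}$ denotes a power whose exponent does \emph{not} depend on $M$. We use two facts from \cite{Ti} about finite subsets of $\mathbb Z^d$. The outer boundary of a connected set is $*$-connected, and the outer $*$-boundary of a $*$-connected set is connected. Here ``outer'' means joined to infinity by a nearest-neighbour path avoiding the set.

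\medskip\noindent\textbf{Step 1: repair.}
As long as there is a bad point, take the first one and resample, in its cube, the parts of the seeds used up to level $j$. For a prescribed sequence of cubes the successive bad events depend on disjoint sets of variables. So the probability of $2M+2$ resamplings is at most $(|\T_{j+1}|\lambda^{-p_0})^{2M+2}\le\frac12\lambda_{j+1}^{-p_0}$.

There are only polynomially many shorter sequences. It therefore suffices to fix one, and to show that w.h.p.\ either it is not the actual sequence or $(H_{j+1},\A_{j+1})$ is regular. For a fixed sequence the repaired seeds are independent and have the original law. Hence Lemma \ref{local} applies to the pairs built from them, and to their comparison with the original pairs.

Let $(\hat H,\hat\A)$ be the repaired pair of level $j$. It has no bad points, so $\hat\A$ is $\lambda$-tame. It agrees with $(H_j,\A_j)$ outside the $n_j$-neighbourhood $\mathcal D$ of the resampled cubes. The original bad points lie in $\mathcal D$, and each point of $\mathcal D$ is within $O(n_j)$ of one of them. Thus the first removal in the definition of $\A_{j+1}$ takes away a set lying between the $\ell/2$- and $\ell$-neighbourhoods of $\mathcal D$. It leaves clusters of diameter $O(\ell)$.

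A component removed next has its outer boundary in one such cluster. That boundary must meet the removed set, since $\hat\A$ is tame. So $U=\hat\A\setminus\A_{j+1}$ lies within $O(\ell)$ of $\mathcal D$. Consequently $\A_{j+1}$ is $\lambda_{j+1}$-tame and $|U|\lesssim s'^{-1/20}$. If there was no bad point, nothing is removed.

\medskip\noindent\textbf{Step 2: gluing.}
Each periodized cube of repaired seeds carries a tuned state $\theta^x$ satisfying (R1)--(R3). We claim that $\theta^x$ and $\theta^y$ differ negligibly within $n_j/5$ of $x$ when $|x-y|\le n_j/10$.

Let $u$ be $\theta^y-\theta^x$ restricted to a ball about $x$ of radius at most $n_j/4$. Then $\|u\|_\infty\le4\delta$. By Lemmas \ref{decay} and \ref{tune}, $u=K^xu+O(\|u\|_\infty^2)$ at depth $2\lambda^4$ in the ball, up to a negligible error. Up to such an error $K^x$ has range $\lambda^4$, and a fixed power of it has norm at most $1/4$ on $\ell^\infty$. Iterating, we get $|u|\le\frac12\|u\|_\infty$, plus a negligible error, at depth $O(\lambda^4)$. Repeating this on $\lambda$ shrinking balls proves the claim.

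Put $\theta_x=\theta^x_x$. By Lemma \ref{decay}, the resulting state on $(\hat H,\hat\A)$ agrees near each $x$ with the state $\theta^x$, up to negligible errors, and its $G$ has range $\lambda^4$ in the same sense. So it is tuned and satisfies (R1) up to negligible errors, and it satisfies (R2) up to a constant factor.

The same is true of (R3). Take a smooth partition $\sum_l\chi_l^2=1$ on the scale $n_j/100$, and let $\E^l,\Gamma^l$ belong to the corresponding cubes. The localization error is $O(\lambda^8n_j^{-2})\|f\|_2^2\le\mu_j\|f\|_2^2$. Hence $\sum_l(\E^l+\mu_j)(\chi_lf)\lesssim(\E+\mu_j)(f)$, and by duality
\begin{equation}\label{glued}
\Gamma_{\mu_j}(\nu)\lesssim\sum_l\Gamma^l_{\mu_j}(\chi_l\nu)\lesssim\lambda\|\nu\|_2^2+\lambda^{-a}\|\nu\|_1^2 .
\end{equation}

Now add on $U$ the noise of the first round, of length $s'$, as in \eqref{ito}. The matrix $G_{\hat\A\hat\A}$ and the functions $g,\theta$ change by $\prec\lambda\sqrt{s'|U|}\le s'^{1/3}$. This is much smaller than $\mu_j$, so all the bounds persist. Tune the state.

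\medskip\noindent\textbf{Step 3: the flow.}
Extend a function $f$ on $\hat\A$ to each $*$-component of the complement by its value at one point of the outer $*$-boundary. This boundary is connected, and by tameness it contains all adjacent active sites. The extension increases $\|\nabla f\|_2^2$ and $\|f\|_2^2$ by at most a factor $O(\lambda^{2d})$. By (R1), $\E(f)\gtrsim\lambda^{-4}\|\nabla f\|_2^2$. Therefore
\begin{equation}\label{poor}
\|f\|_{2^*}^2\le\lambda^{4d}(\E+\mu_{j+1})(f).
\end{equation}

This crude bound lets us replace $\mu_j$ by $\mu_{j+1}$ in \eqref{glued}. Indeed, let $(\E+\mu_{j+1})(f)=1$ and $f_1=\operatorname{sgn}f\,(|f|-1/\lambda)_+$. Then $\E(f_1)\le1$, and $\|f_1\|_2^2\le\lambda^{4+12d}\le1/\mu_j$ by \eqref{poor}. So $\langle\nu,f\rangle\le(2\Gamma_{\mu_j}(\nu))^{1/2}+\|\nu\|_1/\lambda$.

Combining this with \eqref{sob} for $S=\lambda^{4d}$, we obtain \eqref{hyp} with $\mu=\mu_{j+1}$ and $b(s)=\min(\lambda^{-a},\lambda^{7d}\sqrt s)$. Run the flow from $s_j$ to $s'$, and let $G,\theta$ denote the final state. The quantities in (R1) have moved by $\prec\lambda^{-a/2}$, which is much less than $2^{-j}\beta^{-2}$. For large $M$,
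\begin{equation}\label{out}
q\le s'^{1/3},\qquad\|K\|\le s'^{1/10},\qquad\Gamma_{\mu_{j+1}}(\nu)\le2s'^{-1}\|\nu\|_2^2+s'^{1/3}\|\nu\|_1^2 .
\end{equation}
If $|x-y|\ge\rho$ with $\lambda^4\le\rho\le1/s'$, then $G_{xy}$ was negligible at $s=\lambda^3/\rho$ by Lemma \ref{decay}. It has moved since by $\prec b(\lambda^3/\rho)^{1/2}$. Hence
\begin{equation}\label{far}
\hs{G_{xy}}\le\lambda^{O(1)}\big(1+\min(|x-y|,1/s')\big)^{-1/4}.
\end{equation}

\medskip\noindent\textbf{Step 4: restoring the defects.}
First remove the absorber on $U$. Since $s'\|G_{UU}\|\ll1$, this gives
\begin{equation}\label{buffer}
\tilde G=G+G_{\cdot U}\tilde{\mathcal T}G_{U\cdot},\qquad\|\tilde{\mathcal T}\|\lesssim s'.
\end{equation}
On $\hat\A$ the matrix $\tilde G$ still satisfies \eqref{far}, and its rows and columns at sites of $U$ have squared norm $O(1/s')$.

Let $O_1$ and $O_2$ come from the $\lambda$- and $\lambda^{C}$-neighbourhoods of $\mathcal D$, where $C=C(d)$ is fixed below. Their surfaces $\Sigma_1,\Sigma_2$ lie in $U$, have $\lambda^{O(1)}$ sites, and are at distance at least $\ell/4$ from $\A_{j+1}$. Choose the projections $\Pi_x$ of Section 2.2 using $\hat H$. Include in their ranges the $N$-dimensional spaces $F_x$ given by (R1) at the start of Step 2. Let $\Pi_1,\Pi_2$ be their sums over $\Sigma_1,\Sigma_2$.

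Let $B$ be the centred noise used in the flow, with variance $t=s_j-s'$. We realize the second round of noise in $H_{j+1}$ as $B$, except that for $x\in\Sigma_l$ the block $\Pi_xB\Pi_x$ is replaced by
\[
(1-\sigma_l/t)^{1/2}\,\Pi_xB\Pi_x+\sqrt{\sigma_l}\,Y_x .
\]
Here the $Y_x$ are fresh GUE matrices with entries of variance one, $\sigma_1=\lambda^{-4}$, and $\sigma_2\le\sigma_1$ is fixed below. This noise has the correct law. The modifications have norm at most one, and we count them in $w$ in \eqref{Z}.

Let $G_2$ be the resolvent of $H_{j+1}$ with the absorber $s'\theta$ on $\A_{j+1}$. Let $G_1$ be the same resolvent without the modification on $\Sigma_2$. Lemma \ref{local}(iv) applies to $\tilde G$, $G_1$ and $G_2$. We claim that outside $O_l\cup\Sigma_l$, up to negligible errors,
\begin{equation}\label{geo}
G_l-\tilde G=\tilde G_{\cdot\Sigma_l}\mathcal T_l\,\tilde G_{\Sigma_l\cdot},\qquad\mathcal T_l=\mathcal S\,(\Pi_lG_l\Pi_l)\,\mathcal S'+\mathcal S'',
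\end{equation}
where $\mathcal S,\mathcal S',\mathcal S''$ have norm at most $\lambda^{O(1)}$.

To see this, let $Z,Z'$ correspond to $\tilde G,G_l$, and let $\chi$ be the indicator of the complement of $O_l$. With $\mathcal J=\chi Z'-Z\chi$ and $\mathcal J'=Z'\chi-\chi Z$ one has the identity
\[
\chi Z'^{-1}\chi=Z^{-1}\chi+Z^{-1}\big(\mathcal JZ'^{-1}\mathcal J'-\mathcal J\chi\big)Z^{-1}.
\]
By Lemma \ref{local}, up to negligible errors, $\mathcal J$ and $\mathcal J'$ act only on the range of $\Pi_l$ and on sites within $r$ of the boundary of $O_l$. Insert \eqref{low} and its mirror image for $Z'^{-1}$. The Neumann series of $(1-Y)^{-1}$ needs at least $h/r-2$ steps to leave $\Sigma_l$ from these sites. So for large $h$ we may replace $1-\Pi^\perp$ by $\Pi_l$, which proves \eqref{geo}.

By the Minami estimate \eqref{minami}, applied to the diagonal entries of the $Y_x$ on $\Sigma_1$, w.h.p.\ all but $p$ singular values of $\Pi_1G_1\Pi_1$ are at most $\lambda^{O(1)}$. By \eqref{geo} and \eqref{far}, we can now fix $C$ so large that
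\begin{equation}\label{split}
X:=\Pi_2G_1\Pi_2=X_0+X_1,\qquad\operatorname{rank}X_1\le p,\qquad\im X_0\ge1/\Lambda\ \text{ on each }F_x,\ x\in\Sigma_2.
\end{equation}
Here $\Lambda=\lambda^{O(1)}\ge\lambda^3$ is chosen to bound $\|X_0\|$, the rank of $\Pi_2$, and w.h.p.\ the norm of $\mathcal Y=\bigoplus_{x\in\Sigma_2}Y_x$. Note that $\mathcal Y$ is independent of $X$. Put $\sigma=\sigma_2=\Lambda^{-100}$. We claim that w.h.p.
\begin{equation}\label{nores}
\|\Pi_2G_2\Pi_2\|\le\sigma^{-2}.
\end{equation}

We have $\Pi_2G_2\Pi_2=(X^{-1}+\mathcal B)^{-1}$, where $\mathcal B=\sqrt\sigma\,\mathcal Y+O(\Lambda\sigma)$ is Hermitian. If \eqref{nores} fails, there is a unit vector $v$ such that $\phi=X^{-1}v$ satisfies $\|\phi+\mathcal Bv\|\le\sigma^2$. Then $\langle\phi,\im X\,\phi\rangle\le\sigma^2$. Also $v=X_0\phi+X_1\phi$ lies within $O(\Lambda^2\sqrt\sigma)$ of the range of $X_1$. So $\phi=-\sqrt\sigma\,\mathcal Y\xi+O(\Lambda^3\sigma)$ for some $\xi$ in a $\sqrt\sigma$-net of the unit sphere of that range. The net has $O(\sigma^{-p})$ points. With $\Theta=\min(\im X,2\Lambda)^{1/2}$ we obtain
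\begin{equation}\label{small}
\|\Theta\mathcal Y\xi\|\le\Lambda^4\sqrt\sigma .
\end{equation}

Fix $\xi$, and a site $x$ with $\|\xi_x\|^2\ge1/\Lambda$. Let $F'$ consist of the vectors in $F_x\cap\ker X_1$ that are orthogonal to $\xi_x$ and to the spectral subspace $\{\im X>2\Lambda\}$. That subspace has dimension at most $2p$, so $\dim F'\ge5p-1$. By \eqref{split}, $\|\Theta\psi\|^2\ge\|\psi\|^2/\Lambda$ for $\psi\in F'$. The $F'$-component of $\mathcal Y\xi$ is $\|\xi_x\|$ times a standard complex Gaussian vector, and it is independent of the other components. So \eqref{small} has probability $O((\Lambda^{10}\sigma)^{5p-1})$. Summing over the net proves \eqref{nores}.

\medskip\noindent\textbf{Step 5: conclusion.}
By \eqref{far}, \eqref{buffer}, \eqref{geo} and \eqref{nores}, on $\A_{j+1}$ we have $G_2-G=\Phi\Psi^*$ up to a negligible error. The weights $\pi_x=\hs{P_x\Phi}^2+\hs{P_x\Psi}^2$ satisfy
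\[
\max_x\pi_x\le\ve:=\lambda^{O(1)}\ell^{-1/2}=\lambda^{O(1)}s'^{1/(40d)},\qquad s'\sum_x\pi_x\le\lambda^{O(1)}.
\]
Thus $g_x$ and $G_{xy}$ change by $O(\ve)$, and the new $q$ is $\lesssim s'^{1/3}+\lambda^{O(1)}\ve^3$. The entry $K_{xy}$ changes by at most
\[
s'\sqrt{\pi_x\pi_y}\,\big(T_{xy}^{1/2}+T_{yx}^{1/2}\big)+s'\pi_x\pi_y .
\]
By \eqref{ward} this matrix has Hilbert--Schmidt norm at most $\lambda^{O(1)}\sqrt\ve$.

Next, $\E(f)=\im\Tr fWf-\Tr fWfW^*$, and both the old and the new $W$ are contractions. So for $f$ supported on $\A_{j+1}$ the form changes by $O(s'\sum_x\pi_xf_x^2)$. By the dual of the last bound in \eqref{out}, we can write $f=f_1+f_2$ with
\[
s'\|f_1\|_2^2+s'^{-1/3}\|f_2\|_\infty^2\lesssim(\E+\mu_{j+1})(f).
\]
Hence the relative change of $\E+\mu_{j+1}$ is $O(\ve+\lambda^{O(1)}s'^{1/3})$.

Tune once more. Since $a<1/(80d)$, for large $M$ the result satisfies (R1)--(R3) at level $j+1$. This proves Proposition \ref{main}.\qed

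\subsection{Extended states.}

By Step 1 and the finite range of dependence, the origin is removed at level $j+1$ with probability at most $|\T_{j+1}|\lambda_j^{-p_0}$. So for every $j$, with probability at least $3/4$, the origin is active in a regular pair on $\T_j$, and $|g_0-i|\le2\delta$. Let $j\to\infty$ with $k$ and $\eta$ fixed. The absorber and the missing noise tend to zero in norm, in probability. The completions converge in law to $H$ on $\mathbb Z^d$, in the strong resolvent sense. Therefore, in infinite volume,
\[
\mathbb P\big(|g_0-i|\le2\delta\big)\ge3/4\qquad\text{for all }\eta\in(0,1].
\]

The rest follows the ideas of \cite{JL}. Return to the original units and let $I$ be the interval in (a). For almost every $E\in I$ the boundary values of the resolvent exist almost surely. With positive probability $\im G_{ee}(E+i0)>0$ for some orbital $e$, and by ergodicity this probability is one.

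Let $e,e'$ be orbitals joined by a matrix entry of positive variance. The corresponding $2\times2$ block of $G$ is $\mathcal G=(\mathcal H-\mathcal V)^{-1}$, where the self-energy $\mathcal V$ is independent of the Gaussian block $\mathcal H$. Moreover $\im\mathcal G=\mathcal G^*(\im\mathcal V)\mathcal G$. If $\im G_{ee}>0$, then $\im\mathcal V\ne0$, and almost surely $\mathcal Ge'$ avoids its kernel. So positivity spreads to every orbital.

Now write $G_{ee}(z)=(H_{ee}-v(z))^{-1}$. Let $\mathcal N$ be the set of $E\in I$ at which $v(E+i0)$ does not exist in the open upper half-plane. It is almost surely Lebesgue null and is independent of $H_{ee}$. It carries the singular part in $I$ of the spectral measure of $e$. The average of that measure over $H_{ee}$ has a bounded density, so $\mathcal N$ almost surely has measure zero. This proves (a).\qed

\subsection{Localized states.}

In case (b) we use the complete matrix, with $\A=\emptyset$ and $G=(H-i\eta)^{-1}$. Let $\lambda_0$ be a large constant and $\lambda_{j+1}=\lambda_j^M$, and keep the definitions of $n_j$ and $p_0$. We claim that on $\T_j$, with probability at least $1-\lambda_j^{-p_0}$,
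\begin{equation}\label{loc}
\|G_{xy}\|\le\lambda_j^{-p_0}\qquad\text{whenever }|x-y|\ge n_j/10 .
\end{equation}
The proof is the multiscale analysis of \cite{FS}, applied to $Z$ in place of $H$. If $\chi$ is the indicator of a set containing $x$ but not $y$, then
\begin{equation}\label{comm}
(Z^{-1})_{yx}=-\big(Z^{-1}[Z,\chi]Z^{-1}\big)_{yx}.
\end{equation}
For $j=0$ add the edge noise last. By Lemma \ref{local}(ii), $\|[Z,\chi]\|\prec\sqrt\beta$ up to a negligible error. So \eqref{loc} follows from Lemma \ref{local}(iv) if $\beta_0$ is small in terms of $\lambda_0$.

For the induction step take $\lambda=\lambda_j$. Call $v\in\T_{j+1}$ good if its periodized cube of side $n_j$ satisfies \eqref{loc}. Cut off the column at $v$ of that cube's $Z^{-1}$ at distance $n_j/5$, and use it as an approximate column for the large torus. By Lemma \ref{local}, up to a negligible error,
\[
\|(Z^{-1})_{yv}\|\le\tfrac12\max_{|u-v|\le n_j}\|(Z^{-1})_{yu}\|\qquad\text{if $v$ is good and }|y-v|>n_j .
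\]
As in Step 1, with probability at least $1-\frac12\lambda_{j+1}^{-p_0}$ there are no $2M+2$ disjoint bad cubes. Then any $x,y$ at distance at least $n_{j+1}/10$ are separated by a shell of good points of thickness $\lambda n_j$. Iteration and Lemma \ref{local}(iv) show that $(Z^{-1})_{yv}$ is negligible in the middle of the shell. Now \eqref{comm} gives \eqref{loc} at level $j+1$.

In infinite volume we may let constants depend on $k,V,E$. Each resolvent entry exceeds $t$ with probability $O(1/t)$, uniformly in $\eta$ \cite[Ch.~8]{AW}. For $n_j\le|y|\le n_{j+1}$, the ordinary geometric resolvent identity and \eqref{loc} give $\|G_{y0}\|\le\lambda_j^{-p_0/3}$, outside an event of probability $O(\lambda_j^{-p_0/3})$. Since $\lambda_j^{-p_0/3}\lesssim|y|^{-2d}$, the sum $\sum_y\hs{G_{y0}}^2$ is tight as $\eta\downarrow0$. It is also monotone in $\eta$, so its limit is almost surely finite. This holds at every energy in (b). By the Simon--Wolff criterion \cite{SiW}, finiteness of this limit at almost every energy of a set implies almost surely pure point spectrum there. This proves (b).\qed

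\section*{Appendix A: proof of Lemma \ref{local}.}

Follow the construction of $H$ from $H^0$, with $\zeta$ starting at $iL$ and moving as in \eqref{ito}. Call the resulting martingale $\tilde R$, and let $g_x$ refer to it. By \eqref{gue}, initially $|g_x|\lesssim L^{1/2}$. Stop when some $|g_x|$ exceeds twice this bound. The total time is $O(L^{1/4})$, so before stopping $\xi=\zeta-iL$ is $O(L^{3/4})$. By the Ward identity,
\[
\|\tilde R\|\le2/L,\qquad\hs{\tilde RP_x}^2+\hs{P_x\tilde R}^2\lesssim L^{-1/2}.
\]
The quadratic variation of $g_x$ is $O(L^{-5/2}dt)$, so w.h.p.\ we never stop. A row or column of $\tilde R$ has quadratic variation $O(dt/L)$.

Let $F_\rho=\mathbb E\sum_{|x-y|\ge\rho}\hs{\tilde R_{xy}}^2$ for the stopped process. Initially $F_\rho=0$ for $\rho\ge1$. The drift of $\hs{\tilde R_{xy}}^2$ is at most $\sum_{|u-v|\le1}\hs{\tilde R_{xu}}^2\hs{\tilde R_{vy}}^2$. Hence $\frac{d}{dt}F_{2\rho+1}\lesssim L^{-1/2}F_\rho$, and so $F_{2^l-1}\lesssim|\T|L^{-l/4}$ for each fixed $l$. Markov's inequality gives (i) for $\tilde R$, with some range $r_0$, and (ii) follows.

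For (iii) stop the two processes together. Let $D_\rho$ be the expected sum of $\hs{\tilde R_{xy}-\tilde R'_{xy}}^2$ and $|g_x-g'_x|^2$ over sites of depth at least $\rho$. In the difference of the two martingales, a shared noise term is
\[
(\tilde R-\tilde R')_{xu}\,dB_{uv}\tilde R_{vy}+\tilde R'_{xu}\,dB_{uv}(\tilde R-\tilde R')_{vy}.
\]
Noise at small depth is controlled by the tails. Thus $\frac{d}{dt}D_{\rho+r_0+2}\lesssim L^{-1/2}(D_\rho+F_{r_0}+F'_{r_0})$. Iterating gives (iii) for $\tilde R$, and shows that $\xi-\xi'$ is negligible as well.

Finally $R=(1+\tilde R\xi)^{-1}\tilde R$ with $\|\tilde R\xi\|\lesssim L^{-1/4}$. Truncating the Neumann series transfers (i)--(iii) to $R$, with a larger $r$. It also gives $|\Tr R_{xx}-\kappa|\lesssim L^{1/2}$.

We prove (iv) first for the complete matrix. Build it with a last round of length $1/\lambda$ at all sites, and choose $\Pi$, with $\Sigma=\T$, before that round. By \eqref{low}, $\|Z^{-1}\|\lesssim L+\|\Pi Z^{-1}\Pi\|$. Apply \eqref{minami} with $n=1$ to the diagonal entries of the last noise in a basis of the range of $\Pi$. This gives $\|(H-i\eta)^{-1}\|\le\lambda^{A'}$ w.h.p.

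Now let $(H,\A)$ be admissible, and suppose $\|(H-i\eta-\zeta)\psi\|\le\lambda^{-A}$ for a unit vector $\psi$ and an absorber $\zeta$. Taking imaginary parts shows that $\|P_\A\psi\|$ and $\|(H-i\eta)\psi\|$ are $O(\ve)$, where $\ve=\lambda^{(D-A)/2}$. Restart $\tilde R$ at $R$ and add the missing noise, which is supported on $\A$. The martingale $\psi_t=\tilde R_tR^{-1}\psi$ has quadratic variation $\lesssim L^{-1/2}\|P_\A\psi_t\|^2dt$. So with conditional probability at least $1/2$ it ends at a vector $\psi'=\psi+O(\ve)$. The completion $\bar H$ then satisfies
\[
(\bar H-i\eta)\psi'=R^{-1}\psi+(iL+\xi)\psi'=O(L\ve),
\]
because $\xi$ is now supported on $\A$. For large $A$ the previous paragraph excludes this w.h.p.\qed

\section*{Appendix B: proof of Proposition \ref{flow}.}

Use the time $\tau=\log(s_{\rm i}/s)$ and write $\Gamma=\Gamma_\mu$. There are $O(\log\lambda)$ tunings. Put $\Psi_s=\Gamma^{\rm i}+(1+C\delta)/s$ with $C$ large, and fix a small $\ve>0$. Stop as soon as some $g_x$ has moved by $\delta$ or one of the bounds
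\begin{equation}\label{stop}
q\le\lambda^\ve b(s),\qquad\|\theta-g\|_\infty\le\lambda^\ve b(s)^{1/2},\qquad\|K\|\le\lambda^{-c/8},\qquad\Gamma\le(1+\delta)\Psi_s
\end{equation}
fails. We show that w.h.p.\ each bound is strictly improved up to and including that time. By Lemma \ref{tune}, the jumps of $\theta$ are $O(\lambda^\ve b^{1/2})$.

\medskip\noindent\textbf{Entries.}
Both $G_{xy}$ and $g_x$ have quadratic variation at most $q\,d\tau$. Between tunings, $\theta_x-g_x$ is bounded by a multiple of the oscillation of $g_x$. So it is $\prec\lambda^{\ve/2}b^{1/2}$. This improves the second bound in \eqref{stop} and gives the claims on $g_x$ and $G_{xy}$.

\medskip\noindent\textbf{A variance estimate.}
The martingale part of $dW$ is $-W\,d\Omega\,W$, where $d\Omega=\gamma^{-1}dB$ has entries of variance $O(d\tau/s)$. Put $c_{xz}=\hs{W_{xz}}^2+\hs{W_{zx}}^2$. Then $\sum_zc_{xz}^2\lesssim qs^3$, and $\hs{P_zW}^2=\hs{WP_z}^2\lesssim s$.

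Let $Y=WX$ for an arbitrary matrix $X$, and put $e_x=\hs{XP_x}^2$. Then $\sum_z\hs{Y_{zx}}^2\le e_x$ and $\hs{Y_{zx}}^2\lesssim se_x$. The Cauchy--Schwarz inequality gives
\[
\sum_{x,z}\hs{Y_{zx}}^2\,c_{xz}\lesssim\sqrt q\,s^2\hs X^2 .
\]
The same holds for $Y=W^*X$, $XW$ and $XW^*$.

For any such $Y$, consider the vector with components $\sum_z\Tr(d\Omega_zY_{zx}W_{xz})$, or $\sum_z\Tr(d\Omega_zW_{zx}Y_{xz})$. Expand it as $\sum_\alpha\nu^\alpha\,d\Omega_\alpha$ in the entries of $d\Omega$. The last display, and the Cauchy--Schwarz inequality in $x$, give respectively
\begin{equation}\label{var}
\sum_\alpha\|\nu^\alpha\|_2^2\lesssim\sqrt q\,s^2\hs X^2,\qquad\sum_\alpha\|\nu^\alpha\|_1^2\lesssim s\hs X^2 .
\end{equation}

We also use the matrix martingale inequality (cf.\ \cite{Tr}). Let a continuous symmetric matrix martingale $\mathcal M$ of size at most $\lambda^D$ satisfy $(d\mathcal M)^2\le v\,d\tau$. By It\^o's formula $e^{-u^2v\tau/2}\Tr e^{u\mathcal M}$ is a supermartingale for real $u$. So the increments of $\mathcal M$ over bounded intervals are $\prec\sqrt v$ in norm.

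\medskip\noindent\textbf{The matrix $K$.}
It\^o's formula gives $dK=(K^2-K)\,d\tau+d\mathcal M_K$. With $\tilde f=sf/\gamma$,
\[
\langle f,d\mathcal M_Kf'\rangle=-s^{-1}\Tr d\Omega\,\big(W\tilde fW\tilde f'W+W\tilde f'W\tilde fW\big).
\]
Apply \eqref{var} with $X=\tilde fW$, for which $\hs X^2\lesssim s\|f\|_2^2$. This gives $v\lesssim\sqrt q$ for the real and imaginary parts of $\mathcal M_K$. Duhamel's formula yields $\|K\|\prec e^{-\tau/2}\lambda^{-c}+\lambda^\ve b^{1/4}$, including the jumps.

\medskip\noindent\textbf{The matrix $\Gamma$.}
The form $\E$ is the symmetric part of $\mathcal L=\gamma\im g-\gamma T\gamma$. The drift of $T$ is $T^2dt$, and $d\gamma=-\im g\,dt$. Therefore
\[
d\mathcal L=-\mathcal L\gamma^{-2}\mathcal L\,dt+d\mathcal M_{\mathcal L}.
\]
The antisymmetric part of $\mathcal L$ makes a nonnegative contribution to the drift of $\E$. Hence $d\E\ge-\E\gamma^{-2}\E\,dt+d\mathcal M$, where $\mathcal M$ is the symmetric part of $\mathcal M_{\mathcal L}$.

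We have $\langle f,\mathcal Lf'\rangle=\Tr(ff'\im W)-\Tr fWf'W^*$. Using $W-W^*=2iWW^*$, we find
\[
\langle f,d\mathcal M_{\mathcal L}f'\rangle=2\re\Tr d\Omega\,W[f',W^*]\,fW=2\re\Tr d\Omega\,W[f',W^*][f,W].
\]
The second equality holds because $W[f',W^*]W=(W^*f'W-Wf'W^*)/2i$ is anti-Hermitian. Taking $f=P_x$ in the first expression gives a vector as in \eqref{var}, with $X=[f',W^*]$. Taking $f'=P_x$ in the second, the coefficient of $d\Omega_z$ is
\[
W_{zx}\big(W^*[f,W]\big)_{xz}-\big(W[W^*,f]+[W,f]W^*\big)_{zx}W_{xz},
\]
which is again of that type.

By \eqref{hyp} and \eqref{stop}, $\Gamma(\nu)\lesssim\|\nu\|_2^2/s+b\|\nu\|_1^2$. So \eqref{var} and \eqref{ward} give
\[
d\mathcal M\,\Gamma\,d\mathcal M\le v\,\E\,d\tau,\qquad v\lesssim\sqrt q+b\lesssim\lambda^{-c/3}.
\]
Since $0\le\Gamma\E\le1$ and $\gamma=s(1+O(\delta))$, It\^o's formula yields
\[
d\Gamma\le\frac{1+O(\delta)}s\,d\tau+v\Gamma\,d\tau-\Gamma\,d\mathcal M\,\Gamma .
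\]
The first term is at most $d\Psi_s$. On an interval between tunings, let $\Psi$ be the final value of $\Psi_s$, so that $\Gamma\le2\Psi\le4\Psi_s$. The square of $\Psi^{-1/2}\Gamma\,d\mathcal M\,\Gamma\Psi^{-1/2}$ is at most $4v\,d\tau$. Thus the remaining terms and the jumps add up to at most $\lambda^{-c/7}\Psi_s$, w.h.p. This improves the last bound in \eqref{stop}.

\medskip\noindent\textbf{The number $q$.}
Write $\E+\mu$ as the diagonal matrix $\gamma\im g+\mu=s(1+O(\delta))$ minus a matrix with nonnegative entries. Keeping two terms of the Neumann series gives
\[
\Gamma(\nu)\ge(1-O(\delta))\big(\|\nu\|_2^2/s+\langle\nu,T\nu\rangle\big)\qquad\text{for }\nu\ge0 .
\]
Comparison with \eqref{stop} and \eqref{hyp} cancels the leading term and leaves
\[
\langle\nu,T\nu\rangle\lesssim(\delta+e^{-\tau})\|\nu\|_2^2/s+b\|\nu\|_1^2 .
\]
Take $\nu_y=T_{xy}$; columns are treated in the same way. Put $\varphi=s\|\nu\|_2^2$ and $\Xi=s^2\langle\nu,T\nu\rangle$. Then $\Xi\lesssim(\delta+e^{-\tau})\varphi+b$.

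The drift of $\nu_y$ is $s(\nu T)_y\,d\tau$, and its quadratic variation is at most $4\nu_y$ times that. So $\varphi$ has drift at most $(6\Xi-\varphi)\,d\tau$ and quadratic variation at most $16\varphi\Xi\,d\tau$. The function $b$ decays at rate at most $1/2$. For fixed $l$ and small $\delta$, the process $\mathcal X=1+(\varphi/b)^l$ therefore has drift at most $C_l(e^{-\tau}\mathcal X+1)\,d\tau$. By Lemma \ref{tune}, a tuning multiplies $\mathcal X$ by at most $1+\lambda^{-c/8}$. The maximal inequality for supermartingales gives
\[
\mathbb P\big(\sup\varphi/b>\lambda^{\ve/2}\big)\lesssim\lambda^{-l\ve/2}\log\lambda .
\]
For large $l$ this improves the first bound in \eqref{stop}. Since $\ve$ is arbitrary, the proposition follows.\qed

\section*{Appendix C: two facts about Gaussian matrices.}

\noindent\textbf{Proof of \eqref{gue}.}
Let $m_k(z)$ be the empirical Stieltjes transform of a standard $k\times k$ GUE matrix, and $\bar m=\mathbb Em_k$. The eigenvalues form a determinantal process with a Hermitian kernel. Hence $\mathbb Ee^{\sum f}\le\exp\mathbb E\sum(e^f-1)$ for real $f$, the sums being over eigenvalues. As in Bernstein's inequality, every fixed $L^n$-norm of $m_k-\bar m$ is $O(\epsilon)$, where
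\[
\epsilon=\Big(\frac{\im\bar m}{k\im z}\Big)^{1/2}+\frac1{k\im z}.
\]
Integration by parts gives $\mathbb E(m_k^2+zm_k+1)=0$. So $\bar m$ is within $O(\epsilon)$ of a root of $x^2+zx+1$. As $\im z$ grows, $\epsilon$ decreases and the distance between the roots increases. By continuity from $\im z=\infty$ we get $\bar m=m(z)+O(\epsilon)$. In particular $\im\bar m\lesssim\im m(z)+1/(k\im z)$.

In \eqref{gue}, the spectral parameter in the original units has $k\im z=\im w/\varrho$. Both its distance from $E$ and the deficit in the variance are $O((|w|+s^*+\beta)/(k\varrho^2))$. The semicircle transform is $\frac12$-H\"older in each, and \eqref{gue} follows.\qed

\medskip\noindent\textbf{A Minami estimate.}
Let $X$ be a matrix of size $n_*$ with $\im X<0$. Let $v$ be diagonal, with independent Gaussian entries of variance $\sigma$. Then
\begin{equation}\label{minami}
\mathbb P\big(v+X\text{ has $n$ singular values at most }t\big)\le(Cn_*t/\sqrt\sigma)^n .
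\end{equation}
Indeed, $X_t=(v+X-it)^{-1}$ satisfies $\im X_t\ge tX_t^*X_t$. On the event in question, $\im X_t$ therefore has $n$ eigenvalues at least $1/(4t)$. Its principal minors of order $n$ then add up to at least $(4t)^{-n}$. By the Schur complement formula and the lemma of Graf and Vaghi \cite{GV}, the Lebesgue integral of each such minor over its $n$ diagonal variables is at most $\pi^n$. Markov's inequality gives \eqref{minami}. In our applications $(v+X)^{-1}$ is the compression $\Pi G\Pi$.

\end{document}
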